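\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\bE{\mathbb E}
\def\mE{\mathcal E}
\def\mN{\mathcal N}
\def\mM{\mathcal M}
\def\mK{\mathcal K}
\def\mF{\mathcal F}
\def\lam{\lambda}
\def\om{\omega}
\def\Om{\Omega}
\def\si{\sigma}
\def\de{\delta}
\def\ep{\varepsilon}
\def\vphi{\varphi}
\def\na{\nabla}
\def\la{\langle}
\def\ra{\rangle}
\def\dW{\dot W^{1,p}(\R^n)}
\DeclareMathOperator{\vrad}{vrad}
\DeclareMathOperator{\capa}{cap}

\title{A quantitative affine P\'olya--Szeg\H{o} principle and the sharp stability of the affine Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

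\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $p\geq1$, the deficit in the affine P\'olya--Szeg\H{o} principle is equivalent to the Euclidean deficit of the best volume preserving linear image of the function, with a constant independent of the dimension. The same holds for the general affine energies, except for the two fully asymmetric ones. For these we prove a truncated estimate and show that the dimension-free one fails when $p>1$. Euclidean stability estimates therefore pass to the affine setting with no loss in the exponent. In particular, the affine Sobolev inequality on functions of bounded variation is stable with the optimal exponent $1/2$, as conjectured by V.~H.~Nguyen. We also obtain quadratic stability estimates for the Petty projection, $L_p$ Busemann--Petty centroid, affine Faber--Krahn and affine isocapacitary inequalities.
\end{abstract}

\noindent{\small 2020 \emph{Mathematics Subject Classification}: 26D10, 46E35, 52A40.\\
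\emph{Key words and phrases}: affine P\'olya--Szeg\H{o} principle, affine Sobolev inequality, Petty projection inequality, stability estimates.}

\section{Introduction}

Cianchi, Lutwak, Yang and Zhang \cite{CLYZ} proved that symmetric rearrangement does not increase the affine $L_p$ energy of a function. Haberl, Schuster and Xiao \cite{HSX} proved a stronger asymmetric version, and Wang \cite{W15} stated the one-parameter family joining the two. These principles imply the sharp affine Sobolev inequalities of Zhang \cite{Zh} and of Lutwak, Yang and Zhang \cite{LYZ02}. Following an idea of Haddad, Jim\'enez and Montenegro \cite{HJM}, Nguyen \cite{Ng} derived the whole family from the $L_p$ Busemann--Petty centroid inequality and studied the cases of equality. He also proved a stability estimate for the affine Sobolev inequality on $BV(\R^n)$ with exponent $1/(1680n)$. He conjectured that the correct exponent is $1/2$, and he left open a stability version of the general principle. For the symmetric principle one had been given by Wang \cite{W13}.

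Sharp stability of the symmetric affine $L_p$ Sobolev inequality was recently proved for $2\leq p<n$ by Fan, Li and Zhang \cite{FLZ1} and by Frank, Li and Yang \cite{FLY}, and for $1<p<2$ in \cite{FLZ2}. These results concern functions close to the Aubin--Talenti extremals. They do not include $p=1$, which is recorded as an open problem in \cite{FLY}. Mar\'in Sola \cite{MS} extended Nguyen's method to the affine Faber--Krahn and isocapacitary inequalities, where for $p\neq2$ the deficit controls the asymmetry to the power $1680(n+p)$. The large exponents in \cite{Ng,MS} come from B\"or\"oczky's stability theorem for the Petty projection inequality \cite{Bo}. It allows one to bound a Euclidean deficit by a small power of the affine one. The purpose of this paper is to prove a \emph{linear} bound, at the level of the P\'olya--Szeg\H{o} principle itself.

Let $n\geq2$. We write $V$ for Lebesgue measure, $B_2^n$ for the Euclidean unit ball, $\om_n=V(B_2^n)$, and $\si$ for the uniform probability measure on $S^{n-1}$. For $p>1$, let $\dW$ be the space of functions $f$ with $\na f\in L^p$ and $V(\{|f|>t\})<\infty$ for all $t>0$. For $p=1$ the same symbol stands for the space $BV(\R^n)$ of functions $f\in L^{n'}$, $n'=n/(n-1)$, whose gradient $Df$ is a finite measure. In that case $\int\Psi(\na f)\,dy$ means $\int\Psi(dDf/d|Df|)\,d|Df|$. The symmetric decreasing rearrangement of $|f|$ is denoted by $f^\star$. For $\lam\in[0,1]$ put
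\[
\vphi_\lam(t)=\frac2{m_p}\big((1-\lam)t_+^p+\lam t_-^p\big),\qquad m_p=\int_{S^{n-1}}|u_1|^p\,d\si(u).
\]
The general affine energy of $f\neq0$ is
\[
\mE_{\lam,p}(f)=\Big(\int_{S^{n-1}}H_\lam^{-n/p}\,d\si\Big)^{-1/n},\qquad H_\lam(x)=\int_{\R^n}\vphi_\lam(\la x,\na f(y)\ra)\,dy .
\]
This is the normalization of \cite{Ng}. The symmetric energy corresponds to $\lam=1/2$ and the asymmetric one to $\lam=0$. We compare $\mE_{\lam,p}$ with
\[
\mN_p(f)=\min_{A\in SL_n}\|\na(f\circ A)\|_p .
\]
The general affine P\'olya--Szeg\H{o} principle is the first inequality in
\begin{equation}\label{eq:chain}
\|\na f^\star\|_p\leq\mE_{\lam,p}(f)\leq\mN_p(f).
\end{equation}
The second follows from Jensen's inequality and the $SL_n$ invariance of $\mE_{\lam,p}$. Our first main result says that the middle term always lies a definite fraction of the way from the left to the right.

\begin{theorem}\label{thm:main}
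Let $n\geq2$, $p\geq1$, $\lam\in[0,1]$ and $f\in\dW\setminus\{0\}$.
\begin{itemize}
\item[(i)] There is $\theta_p\in(0,1]$, depending only on $p$, such that
\begin{equation}\label{eq:main1}
\mE_{\lam,p}(f)^p-\|\na f^\star\|_p^p\geq\theta_p\min\{\lam,1-\lam\}\big(\mN_p(f)^p-\|\na f^\star\|_p^p\big).
\end{equation}
\item[(ii)] There is $c(n,p)\in(0,1]$ such that
\begin{equation}\label{eq:main2}
\mE_{\lam,p}(f)^p-\|\na f^\star\|_p^p\geq c(n,p)\min\big\{\mN_p(f)^p-\|\na f^\star\|_p^p,\ \|\na f^\star\|_p^p\big\}.
\end{equation}
\end{itemize}
\end{theorem}

By \eqref{eq:chain}, the left side of \eqref{eq:main1} is at most the Euclidean deficit on the right, so the linear dependence cannot be improved. For $p=1$ the energy does not depend on $\lam$, because $Df(\R^n)=0$. For $p>1$, Proposition \ref{prop:examples} shows that the factor $\min\{\lam,1-\lam\}$ has the right order. It also shows that for $\lam\in\{0,1\}$ neither the truncation in \eqref{eq:main2} nor the dependence on $n$ can be removed. We do not determine the best constants. The ones we obtain are not explicit, because a compactness argument is used in each fixed dimension.

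It was known that $\mE_{1/2,p}$ and $\mN_p$ are equivalent, and that they coincide for $p=2$; see Huang and Li \cite{HL}. An equivalence of energies gives no information on small deficits, which are the subject of Theorem \ref{thm:main}. The theorem shows in particular that $\mE_{\lam,p}(f)=\|\na f^\star\|_p$ if and only if some $f\circ A$, $A\in SL_n$, gives equality in the classical principle. No hypothesis on the sign or the critical set of $f$ is needed for this. Likewise, any quantitative form of the Brothers--Ziemer theorem \cite{BZ}, such as the one in \cite{CEFT}, now applies to the general affine principle with the same exponents.

Write $\mE_1=\mE_{1/2,1}$. The affine Sobolev inequality of Zhang \cite{Zh} and Wang \cite{W12} is $\mE_1(f)\geq n\om_n^{1/n}\|f\|_{n'}$. Its extremals form the set $\mM$ of multiples of indicator functions of ellipsoids. For $f\in BV(\R^n)\setminus\{0\}$ let, as in \cite{Ng},
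\[
\de_a(f)=\frac{\mE_1(f)}{n\om_n^{1/n}\|f\|_{n'}}-1,\qquad
d_a(f,\mM)=\inf\Big\{\frac{\|f-g\|_{n'}^{n'}}{\|f\|_{n'}^{n'}}:\ g\in\mM,\ \|g\|_{n'}=\|f\|_{n'}\Big\}.
\]
Our second main result proves Nguyen's conjecture.

\begin{theorem}\label{thm:BV}
For every $n\geq2$ and $f\in BV(\R^n)\setminus\{0\}$,
\[
d_a(f,\mM)\leq\alpha(n)\,\de_a(f)^{1/2}.
\]
The exponent $1/2$ cannot be increased. One may take for $\alpha(n)$ an absolute constant times the constant in the corresponding Euclidean estimate \eqref{eq:FMP}.
\end{theorem}

The proof of Theorem \ref{thm:main} starts, as in \cite{HJM,Ng}, by writing the affine energy as an anisotropic energy whose anisotropy is a centroid body. In a fixed dimension we expand the volume of this body in spherical harmonics, in the manner of Fuglede \cite{Fu}. Spectral gaps for related second variations appear in \cite{Iv,FLZ1,FLY}. Since we expand a convex body and not the function, $f$ need not be close to any particular profile. In high dimensions we argue differently. The centroid body contains a Euclidean ball of dimension-free radius as an $L_p$ summand. We subtract part of this ball, renormalize, and show that the volume is almost unchanged. The subtracted ball produces the term $\mN_p(f)^p$.

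Section 2 collects the background. Theorem \ref{thm:main} is proved in Section 3 and applied to inequalities with $p>1$ in Section 4. Section 5 contains the proof of Theorem \ref{thm:BV} and its geometric forms.

\section{Background Material}

We refer to \cite{Sch} for convex bodies. Let $\mK_0^n$ be the class of convex bodies with the origin in their interior. The support and radial functions of $K\in\mK_0^n$ are $h(K,\cdot)$ and $\rho(K,\cdot)$, and its volume radius is
\[
\vrad(K)=(V(K)/\om_n)^{1/n}=\Big(\int\rho(K,\cdot)^n\,d\si\Big)^{1/n}.
\]
For functions on the sphere, $\|\cdot\|$ is the norm of $L^2(\si)$, $\na_S$ is the spherical gradient, and $\|\phi\|_{H^1}^2=\|\phi\|^2+\|\na_S\phi\|^2$. If $F\geq0$ is convex and positively $p$-homogeneous on $\R^n$, then $F^{1/p}$ is the gauge of $\{F\leq1\}$, and hence a support function. This applies to
\[
T_\lam g(x)=\int_{S^{n-1}}\vphi_\lam(\la x,u\ra)\,g(u)\,d\si(u)
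\]
whenever $g\geq0$. Note that $T_\lam1=|x|^p$.

We use the P\'olya--Szeg\H{o} principle for convex symmetrization in the following form; see \cite{AFTL,VS} and \cite[Sections 2 and 3]{Ng}.

\begin{theorem}\label{thm:aniso}
If $p\geq1$, $K\in\mK_0^n$ and $f\in\dW$, then
\[
\int_{\R^n}h(K,\na f)^p\,dy\geq\vrad(K)^p\,\|\na f^\star\|_p^p .
\]
\end{theorem}

For $p=1$ this is the Wulff inequality integrated over the level sets. For $p>1$ it is usually stated for nonnegative $f\in W^{1,p}(\R^n)$, and it extends to nonnegative $f\in\dW$ by truncation. For general $f$, apply it to $(f_+,K)$ and $(f_-,-K)$ and use $\|\na f^\star\|_p^p\leq\|\na(f_+)^\star\|_p^p+\|\na(f_-)^\star\|_p^p$. The last inequality follows from the classical principle for a sum of disjointly supported translates of $((f_\pm)^\star-\ep)_+$, on letting $\ep\to0$.

The general $L_p$ centroid body of a convex body $L\ni0$ is defined by
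\[
h(\Gamma_{\lam,p}L,x)^p=\frac{n+p}{nV(L)}\int_L\vphi_\lam(\la x,y\ra)\,dy .
\]
It depends continuously on $L$, and $\Gamma_{\lam,p}(AL)=A\Gamma_{\lam,p}L$ for $A\in GL_n$. The following is the general $L_p$ Busemann--Petty centroid inequality \cite{LYZ00,HS}. The full range of parameters is covered by \cite{LYZ10}.

\begin{theorem}\label{thm:BP}
If $n\geq2$, $p\geq1$, $\lam\in[0,1]$ and $L\in\mK_0^n$, then $V(\Gamma_{\lam,p}L)\geq V(L)$, with equality if and only if $L$ is an origin-centered ellipsoid.
\end{theorem}

In a compactness argument the origin may move to the boundary. We treat this case with the shadow systems of Campi and Gronchi \cite{CG}.

\begin{lemma}\label{lem:boundary}
If $L$ is a convex body with $0\in\partial L$, then $V(\Gamma_{\lam,p}L)>V(L)$.
\end{lemma}

\begin{proof}
Suppose that $V(\Gamma_{\lam,p}L)\leq V(L)$. Choose a unit vector $e$ such that $\R e$ meets the interior of $L$. For $y$ in the projection of $L$ on $e^\perp$, let $y+[b(y)-\ell(y),b(y)+\ell(y)]e$ be the chord of $L$ over $y$. For $|t|\leq1$ put $L_t=\{y+re:|r-tb(y)|\leq\ell(y)\}$. These are convex bodies of equal volume, $L_1=L$, and $L_{-1}$ is the mirror image of $L$. Since $|b(0)|=\ell(0)>0$, we have $L_t\in\mK_0^n$ for $|t|<1$.

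Extend $b$ to be constant in the direction $e$. Then $h(\Gamma_{\lam,p}L_t,x)=k(x,t\la x,e\ra)$, where
\[
k(x,r)=\Big(\frac{n+p}{nV(L)}\int_{L_0}\vphi_\lam(\la x,z\ra+rb(z))\,dz\Big)^{1/p}
\]
is a support function on $\R^{n+1}$. Thus $\Gamma_{\lam,p}L_t$ is the image of a fixed compact convex set under the map $(x,r)\mapsto x+tre$. By the theorem of Rogers and Shephard \cite{RS}, its volume is convex in $t$. Hence $V(\Gamma_{\lam,p}L_t)\leq V(L_t)$, and by Theorem \ref{thm:BP} each $L_t$, $|t|<1$, is origin-symmetric. Letting $t\to1$ we get $L=-L$, which contradicts $0\in\partial L$.
\end{proof}

Both of our volume estimates come from the next lemma.

\begin{lemma}\label{lem:roll}
Let $K\in\mK_0^n$, $h=h(K,\cdot)$ and $a>0$, and suppose that $h^p-a|x|^p$ is nonnegative and convex. Let $h$ be differentiable at $u\in S^{n-1}$ and put $r=a\,h(u)^{1-p}$. If $|\na_Sh(u)|\leq r$, then
\[
\rho(K,u)\geq h(u)-r+\sqrt{r^2-|\na_Sh(u)|^2}.
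\]
\end{lemma}

\begin{proof}
Write $h^p=a|x|^p+k^p$, where $k$ is the support function of a compact convex set $K'$. Put $\beta=(k(u)/h(u))^{p-1}$, with $\beta=1$ if $p=1$. By H\"older's inequality $h(x)\geq r|x|+\beta k(x)$, with equality at $x=u$. Choose $z\in K'$ with $\la z,u\ra=k(u)$. Then $\beta z+rB_2^n\subset K$, and $\beta z+ru$ is the support point of $K$ in the direction $u$. That point is $\na h(u)=h(u)u+\na_Sh(u)$. So $K$ contains the ball of radius $r$ centered at $(h(u)-r)u+\na_Sh(u)$. It remains to intersect this ball with $\R u$.
\end{proof}

Finally we recall two facts about a symmetric log-concave random vector $X$. Linear images of $X$ are again symmetric and log-concave.
\begin{itemize}
\item[(L1)] For every seminorm $N$ and $q\geq1$, $(\bE N(X)^q)^{1/q}\leq Cq\,\bE N(X)$ with an absolute constant $C$ (Borell's lemma, \cite[Theorem 2.4.6]{BGVV}).
\item[(L2)] If $X$ takes values in $\R^k$ and has identity covariance, then its density is at most $C_k$ everywhere and at least $c_k$ on $c_kB_2^k$. Here $c_k,C_k>0$ depend only on $k$ (\cite[Theorem 5.14]{LV}).
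\end{itemize}

\section{Proof of Theorem \ref{thm:main}}

Throughout this section we abbreviate
\[
E_\lam=\mE_{\lam,p}(f)^p,\qquad R=\|\na f^\star\|_p^p,\qquad N=\mN_p(f)^p,\qquad P=\|\na f\|_p^p,\qquad s=\frac n{n+p}.
\]
The function $H_\lam$ is convex and $p$-homogeneous. It is positive on the sphere, since a nonzero $f$ vanishing at infinity cannot be monotone in any direction. So $B_{\lam,p}(f)=\{H_\lam\leq1\}$ belongs to $\mK_0^n$ and has radial function $H_\lam^{-1/p}$. We have
\[
E_\lam=\vrad(B_{\lam,p}(f))^{-p},\qquad P=\int H_\lam\,d\si,\qquad B_{\lam,p}(f\circ A)=A^{-1}B_{\lam,p}(f)\quad(A\in SL_n).
\]
In particular $\|\na(f\circ A)\|_p\to\infty$ as $A\to\infty$, so the minimum defining $\mN_p(f)$ is attained. By the reverse Minkowski inequality $E_\lam$ is concave in $\lam$, and $E_\lam=E_{1-\lam}$. Hence
\begin{equation}\label{eq:concave}
E_\lam\geq(1-2\lam)E_0+2\lam E_{1/2}\geq E_0\qquad(0\leq\lam\leq\tfrac12).
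\end{equation}
It therefore suffices to study $\lam=0$ and $\lam=1/2$.

For $L\in\mK_0^n$ with radial function $\rho$, define
\[
g=\frac{\rho^{n+p}}{\int\rho^{n+p}d\si},\qquad w=g-1,\qquad \kappa=\Big(\int g^s\,d\si\Big)^{1/s}=\frac{(\int\rho^nd\si)^{1+p/n}}{\int\rho^{n+p}d\si}\leq1,
\]
and define $K\in\mK_0^n$ by $h(K,\cdot)^p=T_\lam g$. Integration in polar coordinates gives
\begin{equation}\label{eq:ratio}
\frac{V(\Gamma_{\lam,p}L)}{V(L)}=\frac{\vrad(K)^n}{\kappa^{n/p}}.
\end{equation}
If $L=B_{\lam,p}(f)$, Fubini's theorem gives the identity that underlies \cite{HJM,Ng}:
\begin{equation}\label{eq:dual}
\int_{\R^n}T_\lam g(\na f)\,dy=\int H_\lam\,g\,d\si=\frac{\int\rho^nd\si}{\int\rho^{n+p}d\si}=\kappa E_\lam .
\end{equation}
By Theorem \ref{thm:aniso} and \eqref{eq:ratio}, it follows that
\begin{equation}\label{eq:ER}
\frac{E_\lam}R\geq\Big(\frac{V(\Gamma_{\lam,p}L)}{V(L)}\Big)^{p/n}\geq1 .
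\end{equation}

We say that $L$ is in \emph{normal position} if $\int_L|x|^pdx\leq\int_L|Ax|^pdx$ for all $A\in SL_n$. Every $L$ has an $SL_n$ image in normal position. Differentiating at $A=I$ shows that in this position
\begin{equation}\label{eq:iso}
\int u\otimes u\,w(u)\,d\si(u)=0 .
\end{equation}
Thus $w$ has no spherical harmonics of degree $0$ or $2$. Since $E_\lam$, $R$ and $N$ are $SL_n$ invariant, we may assume that $B_{\lam,p}(f)$ is in normal position for the value of $\lam$ under consideration.

\subsection{The estimate in a fixed dimension}

Here $\lam=0$, and constants may depend on $n$ and $p$. By the Funk--Hecke theorem, $T_0$ acts on spherical harmonics of degree $k$ as multiplication by a number $\tau_k$, with $\tau_0=1$ and $|\tau_k|\leq1$. Put
\[
b_k=k(k+n-2)+p-n=(k-1)(k+n-1)+p-1,\qquad \gamma_k=\frac{n+p}{p^2}\,b_k\tau_k^2 .
\]

\begin{lemma}\label{lem:gap}
We have $\gamma_2=1$ and $\gamma:=\sup_{k\geq1,\,k\neq2}\gamma_k<1$.
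\end{lemma}

\begin{proof}
We first recall the classical recurrence
\begin{equation}\label{eq:rec}
\tau_{k+2}=\frac{p-k}{n+p+k}\,\tau_k .
\end{equation}
Let $G$ be a standard Gaussian vector in $\R^n$, let $\mathrm{He}_k$ be the monic Hermite polynomials, and put $a_k=\bE\,\vphi_0(G_1)\mathrm{He}_k(G_1)$. If $Y$ is a homogeneous harmonic polynomial of degree $k$ and $|v|=1$, then $\bE\,\vphi_0(\la G,v\ra)Y(G)=a_kY(v)$. So $\tau_k=a_k/\bE|G|^{p+k}$. From $t\vphi_0'=p\vphi_0$ and $t\,\mathrm{He}_k=\mathrm{He}_{k+1}+k\,\mathrm{He}_{k-1}$, Gaussian integration by parts gives $pa_k=a_{k+2}+ka_k$. Since $\bE|G|^{p+k+2}=(n+p+k)\bE|G|^{p+k}$, \eqref{eq:rec} follows.

In particular $\tau_2=p/(n+p)$ and $\gamma_2=1$. Next, $\tau_1=m_{p+1}/m_p$. By Cauchy--Schwarz, $\tau_1^2\leq m_{p+2}/m_p=(p+1)/(n+p)$, and therefore $\gamma_1\leq1-p^{-2}$.

For $k\geq1$ we have $b_{k+2}=b_k+2(n+2k)$, whence
\[
(n+p+k)^2b_k-(p-k)^2b_{k+2}=(n+2k)\big((n+2p)b_k-2(p-k)^2\big).
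\]
As $(p-k)^2\leq(p-1)^2+(k-1)^2\leq pb_k$, the right side is at least $n(n+2k)b_k$. By \eqref{eq:rec}, $\gamma_{k+2}\leq\gamma_k$ for all $k\geq1$, and $\gamma_4<\gamma_2$. So $\gamma=\max\{\gamma_1,\gamma_4\}<1$.
\end{proof}

\begin{proposition}\label{prop:local}
There are $\eta,c>0$, depending only on $n$ and $p$, with the following property. If $L\in\mK_0^n$ is in normal position and $V(\Gamma_{0,p}L)\leq(1+\eta)V(L)$, then
\[
\|w\|_\infty\leq\frac12\qquad\text{and}\qquad\frac{V(\Gamma_{0,p}L)}{V(L)}\geq1+c\|w\|^2 .
\]
\end{proposition}

\begin{proof}
We first show that $\|w\|_\infty\to0$ uniformly as $\eta\to0$. Let $L_j$ be in normal position, with $V(L_j)=\om_n$ and $V(\Gamma_{0,p}L_j)\to\om_n$. By John's theorem, some $SL_n$ image of $L_j$ has diameter at most $C$. This image contains the origin, so $\int_{L_j}|x|^pdx\leq C$ by minimality. If $z\in L_j$, then $(z+L_j)/2\subset L_j$. Hence $\int_{L_j}|x+z|^pdx\leq2^{n+p}\int_{L_j}|x|^pdx$, and so $|z|\leq C$.

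Thus the $L_j$ are uniformly bounded. Any limit $L$ of a subsequence is a convex body in normal position, with $0\in L$ and $V(\Gamma_{0,p}L)=V(L)=\om_n$. By Lemma \ref{lem:boundary} and Theorem \ref{thm:BP} it is an origin-centered ellipsoid. The ball is the only minimizer of $\int|x|^pdx$ at given volume, so $L=B_2^n$. Hence $L_j\to B_2^n$, and the radial functions converge uniformly to $1$.

We may now assume that $\|w\|_\infty\leq\ep$, where $\ep\leq1/2$ is as small as we wish. Let $\phi=T_0w$ and $h=h(K,\cdot)$. On the sphere, $h=(1+\phi)^{1/p}$ and $|\phi|+|\na_S\phi|\leq C\ep$. The function $h^p-(1-\ep)|x|^p=T_0(w+\ep)$ is nonnegative and convex. So Lemma \ref{lem:roll} applies with $r=1+O(\ep)$ and gives, almost everywhere,
\[
\rho(K,\cdot)^n\geq h^n-\frac n2(1+C\ep)|\na_Sh|^2 .
\]
We expand $h^n$ to second order in $\phi$ and integrate, using $\int\phi\,d\si=0$. If $w=\sum w_k$ is the expansion in spherical harmonics, we obtain
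\begin{align*}
\vrad(K)^n&\geq1-\frac n{2p^2}\big(\|\na_S\phi\|^2+(p-n)\|\phi\|^2\big)-C\ep\|\phi\|_{H^1}^2\\
&=1-\frac s2\sum_{k\neq0,2}\gamma_k\|w_k\|^2-C\ep\|\phi\|_{H^1}^2 .
\end{align*}
Since $\gamma_k$ and $\tau_k$ are bounded, $\|\phi\|_{H^1}\leq C\|w\|$. On the other hand, Taylor's formula gives
\[
\kappa^{n/p}=\Big(\int(1+w)^sd\si\Big)^{1/(1-s)}=1-\frac s2\|w\|^2+O(\ep\|w\|^2).
\]
By \eqref{eq:ratio} and Lemma \ref{lem:gap},
\[
\frac{V(\Gamma_{0,p}L)}{V(L)}\geq1+\Big(\frac{s(1-\gamma)}2-C\ep\Big)\|w\|^2 .
\]
It remains to fix $\ep$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
By \eqref{eq:concave} we may take $\lam=0$. Let $L=B_{0,p}(f)$ be in normal position. If $E_0/R>(1+\eta)^{p/n}$, then $E_0-R\geq cR$ and we are done. Otherwise \eqref{eq:ER} and Proposition \ref{prop:local} give $\|w\|_\infty\leq1/2$ and $\|w\|^2\leq C(E_0/R-1)$. Since $\int g^sd\si\leq1$ and $\int w\,d\si=0$,
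\[
\frac P{E_0}=\int g^{s-1}d\si\,\Big(\int g^sd\si\Big)^{p/n}\leq\int(1+w)^{s-1}d\si\leq1+C\|w\|^2 .
\]
As $E_0\leq CR$, this yields $P-E_0\leq C(E_0-R)$. Hence $N-R\leq P-R\leq C(E_0-R)$.
\end{proof}

\subsection{The estimate in high dimensions}

Here $\lam=1/2$, and \emph{all constants depend only on $p$}. We write $x\asymp y$ for $cy\leq x\leq Cy$. We assume $n\geq n_0(p)$ and increase $n_0(p)$ finitely many times. Let $L$ be an origin-symmetric convex body in normal position, and put
\[
d\nu=g\,d\si,\qquad \phi=T_{1/2}w,\qquad F=T_{1/2}g=|x|^p+\phi .
\]

\begin{lemma}\label{lem:logconcave}
There are $a\in(0,1)$ and $C$ such that $F-a|x|^p$ is nonnegative and convex, and
\begin{equation}\label{eq:eighth}
F(v)\leq C,\qquad\int\la u,v\ra^8d\nu(u)\leq Cn^{-4}\qquad\text{for all }v\in S^{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ be uniformly distributed on the dilate of $L$ for which $\bE|X|^2=n$. By (L1), $\bE|X|^q\asymp n^{q/2}$ for $1\leq q\leq2p+2$. In polar coordinates,
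\begin{equation}\label{eq:nuX}
\int\psi\,d\nu=\frac{\bE\,|X|^p\psi(X/|X|)}{\bE|X|^p}.
\end{equation}
So \eqref{eq:iso} gives, for every unit vector $v$,
\begin{equation}\label{eq:piso}
\bE\,|X|^{p-2}\la X,v\ra^2=\tfrac1n\,\bE|X|^p\asymp n^{p/2-1}.
\end{equation}

We claim that $\varsigma_v^2:=\bE\la X,v\ra^2\asymp1$. By the Paley--Zygmund inequality, $|X|^2\geq n/2$ with probability at least $c$. Now use Markov's inequality for $|X|^2$ and (L2) with $k=1$ for $\la X,v\ra/\varsigma_v$. They show that, with probability at least $c/2$, we have both $n/2\leq|X|^2\leq Cn$ and $|\la X,v\ra|\geq c'\varsigma_v$. Hence the left side of \eqref{eq:piso} is at least $c''n^{p/2-1}\varsigma_v^2$, and $\varsigma_v\leq C$.

The covariance matrix of $X$ has trace $n$ and eigenvalues at most $C$. So $\ell\geq cn$ of its eigenvalues are at least $1/2$. Let $Z_1,\dots,Z_\ell$ be the corresponding coordinates of $X$, normalized to have variance $1$. Then $|X|^2\geq\frac12\sum Z_i^2$, and the right side is $\ell/30$ times the average of $|Z_I|^2=\sum_{i\in I}Z_i^2$ over all index sets $I$ of size $15$. By (L2) with $k=15$, $\bE|Z_I|^{-14}\leq C$. Jensen's inequality gives $\bE|X|^{-14}\leq Cn^{-7}$. Therefore
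\begin{equation}\label{eq:moments}
\bE|X|^q\leq Cn^{q/2}\qquad(-14\leq q\leq2p).
\end{equation}
By Cauchy--Schwarz, \eqref{eq:moments} and (L1), the left side of \eqref{eq:piso} is at most $Cn^{p/2-1}\varsigma_v^2$. So $\varsigma_v\geq c$, and the claim is proved. In the same way
\[
\bE\,|X|^{p-8}\la X,v\ra^8\leq\big(\bE|X|^{2p-16}\big)^{1/2}\big(\bE\la X,v\ra^{16}\big)^{1/2}\leq Cn^{p/2-4},
\]
which by \eqref{eq:nuX} is the second bound in \eqref{eq:eighth}.

Since $m_p\asymp n^{-p/2}$, \eqref{eq:nuX} also gives $F(x)=\beta\,\bE|\la X,x\ra|^p$ with $\beta\asymp1$. Hence $F\leq C$ on the sphere. Let $\Pi$ be a two-dimensional subspace and let $\xi$ be the density of the projection of $X$ on $\Pi$. By the claim and (L2), $\xi\geq c\chi_\Delta$, where $\Delta$ is the centered disc of radius $c$ in $\Pi$. For $x\in\Pi$ we have $c\int_\Delta|\la y,x\ra|^pdy=c'|x|^p$, so
\[
F(x)-\beta c'|x|^p=\beta\int_\Pi|\la y,x\ra|^p\big(\xi(y)-c\chi_\Delta(y)\big)\,dy .
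\]
This is nonnegative and convex on $\Pi$. Every line lies in such a subspace, so the lemma follows.
\end{proof}

The next lemma shows that $\phi$ is negligible in comparison with the deficit $1-\kappa$.

\begin{lemma}\label{lem:small}
We have $\|\phi\|_{H^1}^2\leq C(1-\kappa)/\log n$.
\end{lemma}

\begin{proof}
\emph{Step 1: a kernel that vanishes to fourth order.} Let $\psi(t)=p|t|^{p-1}\operatorname{sgn}t$, so that
\[
\na\phi(x)=m_p^{-1}\int\psi(\la x,u\ra)\,u\,w(u)\,d\si(u).
\]
Let $\alpha_j$ be the coefficients of $\psi$ in the orthonormal Hermite basis. They vanish for even $j$, and $\sum\alpha_j^2\leq C$. For a standard Gaussian vector $G$ and unit vectors $u,v$ we have $\bE\,\psi(\la G,u\ra)\psi(\la G,v\ra)=\sum_j\alpha_j^2\la u,v\ra^j$. Hence
\[
\bE|\na\phi(G)|^2=m_p^{-2}\iint\sum_j\alpha_j^2\la u,v\ra^{j+1}w(u)w(v)\,d\si(u)\,d\si(v).
\]
The term $j=1$ vanishes by \eqref{eq:iso}. Define
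\[
q(t)=\sum_{j\geq3}\alpha_j^2t^{j+1},\qquad Q(z)=\iint q(\la u,v\ra)z(u)z(v)\,d\si(u)\,d\si(v).
\]
Then $0\leq q(t)\leq Ct^4$ on $[-1,1]$, and the quadratic form $Q$ is positive semidefinite. By homogeneity,
\[
\bE|\na\phi(G)|^2=\bE|G|^{2p-2}\,\big(p^2\|\phi\|^2+\|\na_S\phi\|^2\big)\geq cn^{p-1}\|\phi\|_{H^1}^2 .
\]
Consequently
\begin{equation}\label{eq:Q}
\|\phi\|_{H^1}^2\leq Cn\,Q(w).
\end{equation}

From $q\leq Ct^4$ and \eqref{eq:eighth} we get
\begin{equation}\label{eq:HS}
Q(1)\leq Cn^{-2},\qquad\iint q^2\,d\si\,d\si\leq Cn^{-4},\qquad\iint q^2\,d\nu\,d\nu\leq Cn^{-4}.
\end{equation}
The operator with kernel $q$ on $L^2(\si)$ acts as a scalar on the spherical harmonics of each degree $k$. For $k\geq1$ this space has dimension at least $n$. By the second bound in \eqref{eq:HS}, the square of the scalar is then at most $Cn^{-5}$. Thus
\begin{equation}\label{eq:meanzero}
Q(z)\leq Cn^{-5/2}\|z\|^2\qquad\text{whenever }\int z\,d\si=0 .
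\end{equation}

\emph{Step 2: truncation of $g$.} Let $\Theta(t)=st+1-s-t^s\geq0$ and
\[
D=\frac1{1-s}\int\Theta(g)\,d\si=\frac{n+p}p\Big(1-\int g^sd\si\Big)\leq Cn(1-\kappa).
\]
Put $M=n^{1/8}$, $U=\{g>M\}$, $z_1=\min\{g,M\}-1$ and $z_2=(g-M)_+$. We have $\Theta(1)=\Theta'(1)=0$ and $\Theta''\geq s(1-s)M^{-2}$ on $(0,M]$, and $\Theta$ increases on $[1,\infty)$. Hence $\Theta(g)\geq\frac12s(1-s)M^{-2}z_1^2$, and
\[
\|z_1\|^2\leq CM^2D .
\]
For $n\geq n_0$ we have $\log M\geq4$ and $(1-s)\log M\leq1$. So for $t\geq M$,
\[
\frac{\Theta(t)}t\geq\big(1-M^{-(1-s)}\big)-(1-s)\geq(1-s)\big(\tfrac12\log M-1\big)\geq\frac{1-s}4\log M .
\]
It follows that
\[
\mu:=\int z_2\,d\si\leq\nu(U)\leq\min\{1,\,32D/\log n\}.
\]

Write $w=(z_1+\mu)+z_2-\mu$. The first summand has mean zero and norm at most $\|z_1\|$. By \eqref{eq:meanzero}, $Q(z_1+\mu)\leq Cn^{-9/4}D$. Since $0\leq z_2\leq g\chi_U$ and $q\geq0$, Cauchy--Schwarz and \eqref{eq:HS} give
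\[
Q(z_2)\leq\iint_{U\times U}q\,d\nu\,d\nu\leq\nu(U)\Big(\iint q^2\,d\nu\,d\nu\Big)^{1/2}\leq Cn^{-2}\nu(U).
\]
Finally $Q(\mu)=\mu^2Q(1)\leq Cn^{-2}\nu(U)$. As $Q^{1/2}$ is a seminorm, $Q(w)\leq CD/(n^2\log n)$. Together with \eqref{eq:Q} this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:high}
There are $b\in(0,1)$ and $n_0$, depending only on $p$, such that $E_{1/2}\geq bN+(1-b)R$ for all $n\geq n_0$ and all $f$.
\end{proposition}

\begin{proof}
Let $L=B_{1/2,p}(f)$ be in normal position, and let $b=a/2$ with $a$ as in Lemma \ref{lem:logconcave}. Put
\[
\tilde F=\frac{F-b|x|^p}{1-b}=|x|^p+\frac\phi{1-b}.
\]
Then $\tilde F-b|x|^p$ is nonnegative and convex. So $\tilde h=\tilde F^{1/p}$ is the support function of some $\tilde K\in\mK_0^n$, and $\tilde h\asymp1$ on the sphere. Lemma \ref{lem:roll} applies with $r\asymp1$ and gives, almost everywhere,
\[
\rho(\tilde K,\cdot)\geq\tilde h-C|\na_S\tilde h|^2 .
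\]
Indeed, where $|\na_S\tilde h|\leq r$ we use $\sqrt{r^2-y^2}\geq r-y^2/r$. Elsewhere the right side is negative if $C$ is large enough.

Since $\tilde h\asymp1$, we also have $\tilde h\geq1+\frac{\phi}{p(1-b)}-C\phi^2$ and $|\na_S\tilde h|\leq C|\na_S\phi|$. Using $\int\phi\,d\si=0$, we obtain
\[
\vrad(\tilde K)\geq\int\rho(\tilde K,\cdot)\,d\si\geq1-C\|\phi\|_{H^1}^2 .
\]
By Bernoulli's inequality and Lemma \ref{lem:small}, for $n\geq n_0$,
\[
\vrad(\tilde K)^p\geq1-\frac C{\log n}(1-\kappa)\geq\kappa .
\]
Now \eqref{eq:dual} and Theorem \ref{thm:aniso} for $\tilde K$ give
\[
\kappa E_{1/2}-bP=(1-b)\int_{\R^n}\tilde F(\na f)\,dy\geq(1-b)\kappa R .
\]
Divide by $\kappa$ and use $P/\kappa\geq P\geq N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By \eqref{eq:concave} and $E_0\geq R$, it suffices to treat $\lam=1/2$. Proposition \ref{prop:high} covers $n\geq n_0(p)$, so it remains to find a positive constant for each fixed $n$. Let $c=c(n,p)$ be as in part (ii). If $N\leq2R$, then $E_{1/2}-R\geq c(N-R)$. If $N>2R$, then $E_{1/2}\geq(1+c)R$. By John's theorem we may assume that $rB_2^n\subset B_{1/2,p}(f)\subset\sqrt n\,rB_2^n$ for some $r>0$. Then $N\leq P\leq r^{-p}\leq n^{p/2}E_{1/2}$, and so
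\[
E_{1/2}-R\geq\frac c{1+c}\,E_{1/2}\geq\frac c{1+c}\,n^{-p/2}N .\qedhere
\]
\end{proof}

\subsection{Optimality}

\begin{proposition}\label{prop:examples}
Let $p>1$ and $n\geq2$.
\begin{itemize}
\item[(a)] For $0\leq\lam\leq1/2$, the infimum of $(E_\lam-R)/(N-R)$ over all $f$ with $N>R$ is at most $C(n,p)\lam$. In particular, the minimum in \eqref{eq:main2} cannot be dropped when $\lam=0$.
\item[(b)] If \eqref{eq:main2} holds for $\lam=0$ and all $f$, then $c(n,p)\leq C(p)(\log n)/n$.
\end{itemize}
\end{proposition}

\begin{proof}
We use $f=(1-\|x\|_Z)_+$, where $\|\cdot\|_Z$ is the gauge of a body $Z\in\mK_0^n$. For this function $R=V(Z)\vrad(Z)^{-p}$. Let $0<\ep<1$ and $t=\ep^{1-p}$.

(a) For $Z=[-\ep,1]^n$ we find
\[
H_\lam(u)=\frac{(1+\ep)^{n-1}}n\sum_{i=1}^n\big(t\vphi_\lam(u_i)+\vphi_\lam(-u_i)\big).
\]
On the negative orthant of the sphere $H_\lam\leq C(1+\lam t)$, so $E_\lam\leq C(1+\lam t)$. On the whole sphere $H_{1/2}\geq ct$, so $N\geq E_{1/2}\geq ct$. Since $R$ stays bounded, (a) follows as $\ep\to0$.

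(b) Let $Z=B_2^{n-1}\times[-\ep,1]$, and let $m_p'$ be the constant $m_p$ in dimension $n-1$. For $x=(x',x_n)$,
\[
H_\lam(x)=\frac{n-1}n\,V(Z)\,\frac{m_p'}{m_p}\,|x'|^p+\frac{\om_{n-1}}n\big(t\vphi_\lam(x_n)+\vphi_\lam(-x_n)\big).
\]
With constants depending only on $p$, we have $m_p'/m_p\leq1+C/n$ and $m_p\asymp n^{-p/2}$. Hence $H_0\leq(1+C/n)V(Z)$ on $B_2^{n-1}\times[-n^{-2},0]$. This cylinder has volume at least $V(Z)/(2n^2)$. Therefore
\[
\frac{E_0}R\leq\Big(1+\frac Cn\Big)(2n^2)^{p/n}\leq1+C\,\frac{\log n}n .
\]
On the other hand, as $\ep\to0$ we have $V(B_{1/2,p}(f))\to0$. So $N\geq E_{1/2}\to\infty$, while $R$ stays bounded.
\end{proof}

\section{Applications to affine Sobolev-type inequalities}

Theorem \ref{thm:main} applies to every inequality that can be proved by rearrangement. This includes the Sobolev, Morrey--Sobolev, Gagliardo--Nirenberg and logarithmic Sobolev inequalities treated in \cite{Ng}.

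\begin{corollary}\label{cor:transfer}
Let $f\in\dW\setminus\{0\}$, and let $\Phi$ be any number with $0\leq\Phi\leq\|\na f^\star\|_p^p$. Then \eqref{eq:main1} and \eqref{eq:main2} remain true, with the same constants, when $\|\na f^\star\|_p^p$ is replaced by $\Phi$ throughout.
\end{corollary}

\begin{proof}
The replacement increases the left sides by $R-\Phi$. It increases the right sides by at most this amount, since the constants are at most $1$.
\end{proof}

\subsection{General affine $L_p$ Sobolev inequality}

Let $1<p<n$ and $p^*=np/(n-p)$. Let $S_{n,p}$ be the best constant in $\|\na f\|_p\geq S_{n,p}\|f\|_{p^*}$, and let $\mM_p$ be the set of its extremals.

\begin{corollary}\label{cor:Sob}
There is $c>0$, depending only on $n$ and $p$, such that for all $\lam\in[0,1]$ and $f\in\dW\setminus\{0\}$,
\[
\frac{\mE_{\lam,p}(f)}{\|f\|_{p^*}}-S_{n,p}\geq c\inf_{A\in SL_n,\ v\in\mM_p}\Big(\frac{\|\na(f\circ A)-\na v\|_p}{\|\na(f\circ A)\|_p}\Big)^{\max\{2,p\}}.
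\]
\end{corollary}

\begin{proof}
Let $\|f\|_{p^*}=1$. Corollary \ref{cor:transfer} with $\Phi=S_{n,p}^p$ gives
\[
\mE_{\lam,p}(f)-S_{n,p}\geq c\min\{\mN_p(f)-S_{n,p},\,1\}.
\]
Figalli and Zhang \cite{FZ} proved that, if $\|u\|_{p^*}=1$, then
\[
\|\na u\|_p-S_{n,p}\geq c\inf_{v\in\mM_p}\big(\|\na u-\na v\|_p/\|\na u\|_p\big)^{\max\{2,p\}}.
\]
Apply this to $u=f\circ A$, where $A$ realizes $\mN_p(f)$, and note that the infimum is at most $1$.
\end{proof}

For $\lam=1/2$ this recovers the sharp gradient stability proved in \cite{FLZ1,FLZ2,FLY}. The case $\lam\neq1/2$ appears to be new. For $0<\lam<1$, the dimension-free inequality \eqref{eq:main1} also preserves the dependence on $n$ of any Euclidean lower bound for $\|\na u\|_p^p-S_{n,p}^p\|u\|_{p^*}^p$.

\subsection{Affine Faber--Krahn and isocapacitary inequalities}

Let $p>1$ and $1\leq q<p^*$, where $p^*=\infty$ if $p\geq n$. For a bounded open set $\Om$, and for a compact set $Z$ when $p<n$, put
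\begin{align*}
\Lambda_{p,q}(\Om)&=\inf\{\|\na u\|_p^p:\ u\in W_0^{1,p}(\Om),\ \|u\|_q=1\},\\
\capa_p(Z)&=\inf\{\|\na u\|_p^p:\ u\in C_c^\infty(\R^n),\ u\geq1\text{ on }Z\}.
\end{align*}
The affine versions $\Lambda^a_{p,q}$ and $\capa^a_p$ are defined with $\mE_{1/2,p}(u)^p$ in place of $\|\na u\|_p^p$. Let $\Om^\star$ be the centered ball with the volume of $\Om$. Let $\mF(\Om)$ be the infimum of $V(\Om\triangle B)/V(\Om)$ over balls $B$ with the volume of $\Om$, and let $\mF_a(\Om)$ be the same infimum over ellipsoids. The next corollary replaces the exponent $1680(n+p)$ of \cite{MS} by $2$.

\begin{corollary}
For $\Om$ and $Z$ of positive volume,
\[
\Lambda^a_{p,q}(\Om)\geq\big(1+c\,\mF_a(\Om)^2\big)\Lambda_{p,q}(\Om^\star),\qquad
\capa_p^a(Z)\geq\big(1+c\,\mF_a(Z)^2\big)\capa_p(Z^\star),
\]
where $c>0$ depends only on $n$, $p$ and, in the first inequality, $q$.
\end{corollary}

\begin{proof}
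The Euclidean inequalities, with $\Lambda_{p,q}$ and $\capa_p$ on the left and $\mF$ on the right, are proved in \cite{FuZ} and \cite{DMM,Mu}; see \cite[Section 2]{MS} for the passage to compact sets. Let $u$ be admissible for $\Om$, let $A$ realize $\mN_p(u)$, and put $\vartheta=\theta_p/2$. By \eqref{eq:main1},
\begin{align*}
\mE_{1/2,p}(u)^p&\geq(1-\vartheta)\|\na u^\star\|_p^p+\vartheta\|\na(u\circ A)\|_p^p\\
&\geq(1-\vartheta)\Lambda_{p,q}(\Om^\star)+\vartheta\Lambda_{p,q}(A^{-1}\Om).
\end{align*}
Now use the Euclidean inequality and $\mF(A^{-1}\Om)\geq\mF_a(\Om)$. The proof for the capacity is the same.
\end{proof}

\section{Stability of the affine Sobolev inequality}

Let $\de(f)=|Df|(\R^n)/(n\om_n^{1/n}\|f\|_{n'})-1$, and define $d(f)$ as $d_a(f,\mM)$ but with balls in place of ellipsoids. Fusco, Maggi and Pratelli \cite{FMP07} (see also \cite{FMP13}) proved that
\begin{equation}\label{eq:FMP}
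d(f)\leq\alpha_0(n)\,\de(f)^{1/2}\qquad\text{for all }f\in BV(\R^n)\setminus\{0\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:BV}]
Apply Corollary \ref{cor:transfer} with $p=1$, $\lam=1/2$ and $\Phi=n\om_n^{1/n}\|f\|_{n'}$. Together with \eqref{eq:chain} it gives
\begin{equation}\label{eq:equiv}
\de_a(f)\leq\min_{A\in SL_n}\de(f\circ A)\leq\frac2{\theta_1}\,\de_a(f).
\end{equation}
Since $d_a(f,\mM)\leq d(f\circ A)$ for every $A\in SL_n$, the estimate follows from \eqref{eq:FMP}, with $\alpha(n)=(2/\theta_1)^{1/2}\alpha_0(n)$.

To see that the exponent is optimal, fix a spherical harmonic $Y\neq0$ of degree $4$. For small $t>0$ let $\Om_t$ be the star body with radial function $(1+tY)^{1/n}$. Its volume is $\om_n$. Its perimeter is a smooth function of $t$, minimal at $t=0$. So $\de_a(\chi_{\Om_t})\leq\de(\chi_{\Om_t})=O(t^2)$. We show that $d_a(\chi_{\Om_t},\mM)\geq ct$.

Let $Z$ be an ellipsoid, let $|a|^{n'}V(Z)=\om_n$, and put $e=\|\chi_{\Om_t}-a\chi_Z\|_{n'}^{n'}$. We may assume $e\leq t$. Both $V(\Om_t\setminus Z)$ and $|a|^{n'}V(Z\setminus\Om_t)$ are at most $e$. Hence $|a|^{n'}\geq1/2$ for small $t$, and $V(\Om_t\triangle Z)\leq3e$. In particular $V(B_2^n\triangle Z)\leq Ct$.

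Write $Z=x_0+(I+S)B_2^n$ with $I+S$ symmetric and positive definite, and let $\zeta$ be the norm of $(x_0,S)$. Convergence in measure of convex bodies to a ball implies Hausdorff convergence, so $\zeta$ is small. We have
\[
\rho(Z,u)^n=1+n\la x_0,u\ra+n\la Su,u\ra+O(\zeta^2).
\]
This gives $V(B_2^n\triangle Z)\geq c\zeta$, so $\zeta\leq Ct$. As $Y$ is orthogonal to all polynomials of degree at most $2$,
\[
3e\geq\om_n\int|1+tY-\rho(Z,\cdot)^n|\,d\si\geq\frac{\om_n}{\|Y\|_\infty}\int\big(1+tY-\rho(Z,\cdot)^n\big)Y\,d\si\geq ct-Ct^2 .\qedhere
\]
\end{proof}

For a set $\Om$ of finite perimeter and finite positive volume, let $\Pi_1^*\Om$ be its polar projection body, normalized by $\Pi_1^*B_2^n=B_2^n$. Then
\[
\de_a(\chi_\Om)=\Big(\frac{\om_n^n}{V(\Pi_1^*\Om)V(\Om)^{n-1}}\Big)^{1/n}-1
\]
is the deficit in the Petty projection inequality. We denote by $\de_{BM}$ the logarithmic Banach--Mazur distance, with translations allowed.

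\begin{corollary}\label{cor:Petty}
Let $V(\Om)=\om_n$ and $\ep=\de_a(\chi_\Om)$. Some volume preserving affine image $\Om'$ of $\Om$, with outer normal $\nu_{\Om'}$, satisfies
\[
V(\Om'\triangle B_2^n)^2+\int_{\partial^*\Om'}\Big|\nu_{\Om'}(x)-\frac x{|x|}\Big|^2d\mathcal H^{n-1}(x)\leq C(n)\,\ep .
\]
If $\Om$ is convex and $\ep\leq\ep_0(n)$, then
\[
\de_{BM}(\Om,B_2^n)\leq C(n)\begin{cases}\ep^{1/2},&n=2,\\ (\ep\log(1/\ep))^{1/2},&n=3,\\ \ep^{2/(n+1)},&n\geq4.\end{cases}
\]
\end{corollary}

\begin{proof}
By \eqref{eq:equiv}, some $SL_n$ image of $\Om$ has isoperimetric deficit at most $2\ep/\theta_1$. With the isoperimetric deficit in place of $\ep$, and after a translation, the first estimate is the theorem of Fusco and Julin \cite{FJ}. The second is Fuglede's bound \cite{Fu} for the Hausdorff distance from a convex body to a ball.
\end{proof}

The second estimate improves the exponent $1/(1680n)$ of \cite{Bo}. The example $\operatorname{conv}(B_2^n,\pm(1+t)e_1)$ given there shows that $2/(n+1)$ is optimal for $n\geq4$.

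We end with the corresponding quadratic estimate for centroid bodies. Stability estimates with exponents of order $n+p$ were given for origin-symmetric bodies in \cite{Ng,MS}.

\begin{corollary}
For $p\geq1$, $\lam\in[0,1]$ and $L\in\mK_0^n$,
\[
\frac{V(\Gamma_{\lam,p}L)}{V(L)}\geq1+c\inf_Z\Big(\frac{V(L\triangle Z)}{V(L)}\Big)^2,
\]
where $Z$ ranges over the origin-centered ellipsoids of volume $V(L)$, and $c>0$ depends only on $n$ and $p$.
\end{corollary}

\begin{proof}
The body $\Gamma_{\lam,p}L$ contains $(1-\lam)\Gamma_{0,p}L+\lam(-\Gamma_{0,p}L)$. By the Brunn--Minkowski inequality it therefore suffices to treat $\lam=0$. Let $L$ be in normal position with volume $\om_n$. The infimum is at most $4$, so we may assume that Proposition \ref{prop:local} applies. Then $\rho(L,\cdot)^n=g^s/\int g^sd\si$ and $\|w\|_\infty\leq1/2$. Hence $V(L\triangle B_2^n)=\om_n\int|\rho(L,\cdot)^n-1|\,d\si\leq C\|w\|$, and the proposition gives the result.
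\end{proof}

\end{document}
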